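# The circle packing of the uniform infinite planar triangulation converges to Liouville quantum gravity

Claude

*Autonomous unpublished manuscript*

## 1. Results

Benjamini and Timár asked whether parabolic unimodular triangulations have stationary circle packings, and Khezeli constructed counterexamples. Behind this lies the question of what the circle packing of a random triangulation looks like at large scales. For uniform triangulations the conjectured answer is Liouville quantum gravity (LQG) with $\gamma=\sqrt{8/3}$; see Duplantier–Sheffield (2011) and Le Gall's 2014 ICM lecture. We prove this in infinite volume.

Let $\mathbb T$ be the simple uniform infinite planar triangulation (UIPT). It has a locally finite circle packing $(P_v)$ in $\mathbb C$, unique up to similarities (He–Schramm; Gurel-Gurevich–Nachmias). Centre the root circle at $0$ and apply an independent uniform element of $O(2)$. Write $c_v,r_v$ for the centres and radii. Let $R_n$ be the least $R$ such that $\overline B(0,R)$ contains at least $n$ centres.

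Let $\mu$ be the area measure of the $\gamma$-quantum cone, and let $R_*=\inf\{R:\mu(B(0,R))\ge1\}$.

**Theorem 1.** As $n\to\infty$:

1. $\frac1n\sum_v\delta_{c_v/R_n}$ converges in law, for the vague topology, to $\mu(R_*\,\cdot)$.
2. There are no macroscopic circles: for every $K$, $\max\{r_v:P_v\cap B(0,KR_n)\neq\emptyset\}/R_n\to0$ in probability.

Theorem 3 below is stronger. It locates every circle, and shows that the percolation exploration converges jointly to space-filling SLE$_6$.

**Corollary.** The UIPT itself, made unimodular by inverse-degree biasing, has no stationary circle packing.

Indeed, the ergodic theorem would otherwise make the limit in Theorem 1 a multiple of Lebesgue measure, whereas $\mu$ is singular.

**Previous results.** This account and the citations are from memory.

- Holden and Sun proved convergence of uniform triangulations to LQG under the Cardy embedding, which is defined by percolation probabilities.
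- For mated-CRT maps, which are built from LQG itself, Gwynne, Miller and Sheffield proved convergence of the Tutte embedding. Gurel-Gurevich, Jerison and Nachmias excluded macroscopic circles for those maps.
- Ivrii and Marković treated circle packings of random Delaunay triangulations. Holden and Yu treated ergodic scale-free environments under moment assumptions, with announced applications to mated-CRT and spanning-tree-weighted maps.
- Gwynne, Holden and Sun compared the UIPT with LQG by strong coupling. Gwynne and Miller deduced energy estimates that lose polylogarithmic factors.

To my knowledge, both parts of Theorem 1 were open. The main new step, Proposition 9, is an energy bound with no logarithmic loss. It makes subsequential limits quasiconformal images of LQG, and a resampling argument then shows that they are conformal. I do not treat finite spheres or the graph metric.

I borrow the use of strong coupling from Gwynne–Holden–Sun, the idea of measuring energy from a Lebesgue-typical point from Gwynne–Miller–Sheffield, and the length–area method from He–Schramm.

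**Conventions.** For a disc $B$, $kB$ is its concentric dilate. The unit disc is $\mathbb D$, and $|A|$ is Lebesgue measure. Minima and inequalities of vectors are coordinatewise. Similarities and quasiconformal maps may reverse orientation.

## 2. Published results used

### 2.1 The encoding

Let $w=(w_i)_{i\in\mathbb Z}$ be i.i.d. uniform on $a=(1,0)$, $b=(0,1)$, $c=(-1,-1)$. Let $S$ be the linearly interpolated walk with these steps and $S_0=0$.

The Bernardi–Holden–Sun bijection [BHS] maintains a left and a right stack of *nodes*, whose heights are the coordinates of $S$. Consecutive nodes in a stack are joined by an edge. The two top nodes at time $i$ are joined by the *top edge* $e_i$.

- A step $a$ (resp. $b$) glues a triangle to the top edge and pushes its new node onto the left (resp. right) stack.
- A step $c$ pops both top nodes. The top edge is glued to the stack edge below the older node, and the stack edge below the younger node becomes the top edge. Thus the younger node is identified with the new top of the opposite stack. We say that the older node is *closed*.

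The resulting map $\mathbb M$ is the loopless UIPT, the $e_i$ enumerate its edges, and shifting $w$ re-roots it [BHS].

Deleting the finite sides of all 2-cycles and merging parallel edges leaves an infinite simple, hence 3-connected, triangulation, the *core*. With positive probability the root face belongs to the core, and conditionally on this the core is the simple UIPT [AS]. Until the proof of Theorem 1, $\mathbb T$ denotes the unconditioned core.

A vertex $v$ of $\mathbb M$ is a finite class of nodes. Exactly one of them is closed, at a time $t_v$, and its lifetime contains those of the others. If $v$ is an endpoint of $e_i$, following the identifications gives times $i=i_0<\dots<i_k=t_v$ such that

$$\begin{gathered}i_{j+1}\text{ is the first time after }i_j\text{ that a specified coordinate of }S\text{ has fallen by }1,\\ S_{i_j}=\min_{[i_0,i_j]}S\quad\text{for }j<k.\end{gathered}\tag{2.1}$$

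The second property holds because, when the younger node is popped, the older one has been in the opposite stack throughout its lifetime.

By the ergodic theorem, $\{t_v:v\in\mathbb T\}$ has a deterministic density $\theta>0$.

### 2.2 LQG and SLE

Let $Q=2/\gamma+\gamma/2>2$. Let $h$ be the $\gamma$-quantum cone in its circle-average embedding. Let $\eta$ be an independent whole-plane space-filling SLE$_6$, parametrized by $\mu=\mu_h$, with $\eta(0)=0$. Let $h^0$ be a whole-plane Gaussian free field (GFF) with circle average $h^0_1(0)=0$.

**(L1) The cone** [DMS]. We may take $h=h^0-\gamma\log|\cdot|$ on $\mathbb D$. Near any $z$ with $|z|\ne0,1$, the law of $h$ is absolutely continuous with respect to that of $h^0$. The law of $(h,\eta)$ is rotation invariant, and that of $\mu$ is also reflection invariant. The law of $(h,\eta)$ is preserved by dividing mass by $b$ and shrinking the plane by a random factor that tends to infinity with $b$.

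**(L2) Mating of trees** [DMS]. The boundary length process $Z=(L,R)$ is a two-sided Brownian motion, which we normalize to have the covariance of $S$. It determines $(h,\eta)$ up to rotation. Put
$$d_L(s,t)=L_s+L_t-2\min_{[s,t]}L,\qquad d=\min(d_L,d_R),$$
with $d_R$ defined likewise.

- The trees coded by $d_L,d_R$ are mapped by $\eta$ to the trees of left and right outer boundaries of $\eta$. Tree length is quantum length.
- The curve is continuous, proper and onto. We have $\eta(s)=\eta(t)$ exactly when $s,t$ are joined by finitely many pairs with $d=0$. A fixed point is a.s. visited once, and so is $\eta(t)$ for fixed $t$.
- The increments of $Z$ on a compact interval $I$ determine $O_I=\operatorname{int}\eta(I)=\mathbb C\setminus\eta(\mathbb R\setminus I^\circ)$, decorated by the curve, up to conformal maps.

**(L3) Locality** [MS, GMS]. The unparametrized curve is a function of an independent GFF $\hat h$, defined modulo a fixed period, whose law is translation and dilation invariant. The segments of $\eta$ in a disc, with their quantum masses and boundary lengths, are determined by the two fields in any neighbourhood of the closed disc.

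The germ σ-field of $(h^0,\hat h)$ at a point is trivial. For distinct $z,z'\in\mathbb D$, the restrictions to $B(z,\delta)$ and $B(z',\delta)$ become independent in total variation as $\delta\to0$. This last fact follows from absolute continuity with respect to the product law, germ triviality and backward martingale convergence.

**(L4) Estimates.**

- The $\mu_{h^0}$-mass of a disc has moments of every order below $4/\gamma^2=3/2$. For $p>0$ and $r\le1$, $\mathbb E\,\mu_{h^0}(B(z,r))^{-p}\le C_pr^{-C_p}$, locally uniformly in $z$. For both $h$ and $h^0$, there is $a>0$ with $\mathbb E\,\mu(B(0,R))^a\le CR^C$ for $R\geq1$ [RV, DMS].
- A.s., $|h^0_r(z)|\le(2+o(1))\log(1/r)$ as $r\to0$, locally uniformly in $z$ [HMP].
- For every $p$, with probability $1-O(\rho^p)$, every segment of $\eta$ in a given bounded set with diameter at least $\rho$ contains a disc of radius $\rho^2$ [GHM].
- The segment of $\eta$ between its first and last visits to a given bounded set leaves $B(0,R)$ with probability $O(R^{-a})$, for some $a>0$ [HoS].

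Two consequences will be used. First, for every $p$ and every compact set there is $\delta>0$ such that

$$\mathbb P(\text{some segment of mass}\le u\text{ meeting the set has diameter}>u^\delta)=O(u^p).\tag{2.2}$$

To see this, apply the third estimate with $\rho$ of order $u^\delta$, and the negative moments to a grid of discs. This proves (2.2) for $h^0$, hence also for $h$ on compact subsets of $\mathbb D$.

Second, for both fields and every bounded $A$, the first and fourth estimates give

$$\sup\{|t|:\eta(t)\in A\}\text{ has a finite moment of some positive order.}\tag{2.3}$$

### 2.3 Circle packings

**(HS)** [HeS]. Let $\Omega,\Omega'$ be bounded simply connected domains. Consider a sequence of triangulated closed discs, each packed both in $\Omega$ and in $\Omega'$ with the same orientation. Suppose that the radii tend to $0$, the boundary circles approach the respective boundaries, and some fixed point of $\Omega$ lies in the carriers and has images in a compact subset of $\Omega'$. Then the maps between the packings converge locally uniformly, along a subsequence, to a conformal map. No degree bound is required.

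## 3. A coupling with a local, pathwise error bound

Lebesgue-typical points correspond to exceptional times of $Z$, so we need an error bound valid at all times. We use the dyadic construction of Komlós, Major and Tusnády. Put $g(I)=1+(\operatorname{osc}_IZ)^2/|I|$.

**Lemma 2.** The word $w$ can be constructed as a function of $Z$ so that, for every interval $J$ with $|J|\ge1$,

$$\operatorname{osc}_J(S-Z)\le C\log(e+|J|)\sup_{|I|\ge1,\ I\cap J\ne\emptyset}\Big(1\wedge\frac{|J|}{|I|}\Big)^{1/4}g(I).\tag{3.1}$$

*Proof.* Let $H$ be a sum of at most $m$ independent Bernoulli variables, with variance $\sigma^2$, quantile-coupled to a standard normal $\xi$. Then

$$|H-\mathbb EH-\sigma\xi|\le C(1+\xi^2),\qquad |H-\mathbb EH|\le C\sqrt m(1+|\xi|).\tag{3.2}$$

The first bound is the standard quantile inequality. It follows from Cramér's moderate deviation estimate when $\sigma$ is large and $|\xi|\le c\sigma$, and from Bernstein's inequality otherwise. The second follows from the first and $|H-\mathbb EH|\le m$. Binomial and hypergeometric variables are such sums, the latter by a theorem of Vatutin and Mikhailov.

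Start with the blocks $[0,1],[1,2],[2,4],\dots$ and their reflections. In each block, generate the number of $a$'s and then the number of $b$'s by binomial quantile coupling with the increment of $Z$.

Now bisect repeatedly. Suppose that a block $I$ of length $m$ has letter counts $N_a,N_b$ and walk increment $S_I$. Put $u_I=|S_I|/\sqrt m$. Generate the left-half count $N_a'$, and then $N_b'$ given $N_a'$, by hypergeometric quantile coupling with independent standard normals $\xi_1,\xi_2$.

Write $\Delta=N_a'-N_a/2$. The first hypergeometric law has mean $N_a/2$ and variance $m/18+O(1+u_I\sqrt m)$. The second has mean $N_b/2-\Delta/2+O(|\Delta|u_I/\sqrt m)$ and variance $m/24+O(1+u_I\sqrt m+|\Delta|)$. By (3.2),

$$\Big(N_a'-\frac{N_a}2,\ N_b'-\frac{N_b}2\Big)=\Big(\sqrt{\tfrac m{18}}\,\xi_1,\ -\tfrac12\sqrt{\tfrac m{18}}\,\xi_1+\sqrt{\tfrac m{24}}\,\xi_2\Big)+O(1+u_I^2+|\xi|^2).$$

After the linear change from counts to walk coordinates, the Gaussian vector has the law of the midpoint displacement of the bridge of $Z$ on $I$. Define $\xi$ by making them equal. These displacements and the initial increments are independent, so $w$ has the correct law. Also $|\xi|^2\le Cg(I)$.

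Let $D_I=|S_I-Z_I|$, where $Z_I$ is the increment of $Z$. For either half $I'$ of $I$,
$$u_{I'}\le u_I/\sqrt2+C\sqrt{g(I)},\qquad D_{I'}\le D_I/2+C(u_I^2+g(I)).$$
For a large constant $C_0$, the quantity $V_I=D_I+C_0u_I^2$ therefore satisfies $V_{I'}\le\frac34V_I+Cg(I)$. On initial blocks, (3.2) gives $V_I\le Cg(I)$.

Since $\frac34\,2^{1/4}<1$, iteration gives
$$D_I\le C\max_{\tilde I\supseteq I}(|I|/|\tilde I|)^{1/4}g(\tilde I),$$
the maximum being over blocks. Every subinterval of $J$ is a union of $O(\log(e+|J|))$ blocks and at most two parts of unit blocks. Summing proves (3.1). ∎

Let $\varepsilon$ range over reciprocals of integers. Apply Lemma 2 to $\varepsilon^{-1/2}Z_{\varepsilon\cdot}$. For each $\varepsilon$ this gives a word, maps $\mathbb M$ and $\mathbb T$, and a walk $Z^\varepsilon_t=\sqrt\varepsilon S_{t/\varepsilon}$. Put $\operatorname{err}(J)=\operatorname{osc}_J(Z^\varepsilon-Z)$.

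Let $\Lambda(s,t)=\log(e+|s|+|t|+|t-s|^{-1})$. The Brownian modulus of continuity gives that

$$\sup_{s<t}\frac{|Z_t-Z_s|}{\sqrt{t-s}\,\Lambda(s,t)}\quad\text{has all moments.}\tag{3.3}$$

Hence a.s., for each bounded $J$,

$$\operatorname{err}(J)=O(\sqrt\varepsilon\log^3(1/\varepsilon)).\tag{3.4}$$

Define the *position* of a vertex by $x_v=\eta(\varepsilon t_v)$.

**Theorem 3.** The packings of $\mathbb T$ can be normalized by similarities so that, for each compact $A$,
$$\max\{|c_v-x_v|+r_v:\ x_v\in A\text{ or }P_v\cap A\ne\emptyset\}\to0\quad\text{in probability as }\varepsilon\to0.$$

## 4. The Euclidean size of a vertex

The following definition is a version of (2.1) that tolerates errors. A *$u$-chain* is a sequence $t_0<\dots<t_k$ such that
$$d(t_j,t_{j+1})\le u\quad\text{and}\quad Z_{t_j}\le\min_{[t_0,t_j]}Z+(u,u)\qquad\text{for }j<k.$$

For a disc $B$, let $\lambda(B)$ be the smaller of the following two numbers:

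- $\inf\{d(s,t):\eta(s)\in2B,\ \eta(t)\notin3B\}$;
- the infimum of $u$ for which some $u$-chain has $\eta(t_0)\in B$ and $\eta(t_k)\notin2B$.

The variable $\lambda(B)$ depends only on the unparametrized curve and $h|_{4B}$. Indeed, the first number is the least length of a tree arc crossing $3B\setminus2B$. For the second, stop the chain at its first point outside $2B$. Each defining condition then says that a tree arc with an endpoint in $2B$ has length at most $u$. When $u$ is below the first number, such arcs stay in $3B$.

**Lemma 4.** For the cone, if $\overline{4B}\subset\mathbb D$, then $\lambda(B)^{-1}$ has all moments.

*Proof.* Fix $p$. By (2.2) and (2.3), there are $A,\delta>0$ such that, outside probability $O(u^p)$:

- $\eta^{-1}(\mathbb D)\subset[-u^{-A},u^{-A}]$;
- every segment of duration at most $u^2$ meeting $\overline{3B}$ has diameter at most $u^\delta$.

Put $n=\lceil\log^2(1/u)\rceil$. Measure time in units of $u^2$ and length in units of $u$. For each integer $j$ in the time window we make three claims, each failing with probability at most $Ce^{-cn}$. A union bound then gives them for all $j$.

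*(i) We have $\operatorname{osc}_{[j-1,j]}Z\le n$.* This is a Gaussian tail bound.

*(ii) In either tree, the ancestral arcs of length at most $1$ starting from times in $[j-1,j]$ are covered by $n^2+1$ unit time intervals.*

Consider $L$. After time $j$, these arcs are represented by times at which $L$ equals its running minimum since $j$ and is at least $L_j-n-1$. Let $\sigma_0=j$, and let $\sigma_{i+1}$ be the first running-minimum time at or after $\sigma_i+1$. During each $[\sigma_i,\sigma_i+1]$ the minimum falls by at least $1$ with a fixed positive conditional probability. So $n^2$ trials suffice.

*(iii) The non-final times of all $1$-chains starting in $[j-1,j]$ are covered by $n^2+1$ unit intervals.*

Call $t\ge j$ *low* if $Z_t\le\min_{[j,t]}Z+(1,1)$. Non-final chain times after $j$ are low. Define $\sigma_i$ as before, using low times. Say that $\sigma=\sigma_i$ *blocks* if there are $\sigma<x<y<\sigma+1$ such that:

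- both coordinates of $Z-Z_\sigma$ are at least $-1$ on $[\sigma,x]$;
- at each time in $[x,y]$, at least one of them exceeds $1$;
- each of them goes below $-3$ somewhere in $[x,y]$.

This has a fixed positive conditional probability: the path can closely follow the polygon through $(0,0),(2,2),(-4,2),(2,2),(2,-4)$. So we may assume that at least $n+1$ of the first $n^2$ trials block. (If some $\sigma_i$ with $i\le n^2$ is infinite, the claim is immediate.)

Each block lowers both running minima by at least $2$. At the $(n+1)$st block, (i) therefore gives $Z\ge Z_\sigma-(1,1)$ on all of $[j-1,x]$. Hence $d(s,t)>1$ whenever $s\in[j-1,x]$ and $t\ge y$. Since $[x,y]$ contains no low time, all non-final chain times precede $x$. This proves (iii).

A tree arc consists of two ancestral arcs. By (ii), an arc of length at most $1$ starting in $2B$, stopped on leaving $3B$, has Euclidean diameter $O(n^2u^\delta)$. For small $u$ it therefore cannot leave $3B$.

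A chain is increasing, so by (iii) it changes covering interval $O(n^2)$ times. A chain from $B$, stopped on leaving $2B$, thus moves a distance $O(n^4u^\delta)$. For small $u$ it cannot leave $2B$. Hence $\mathbb P(\lambda(B)<u)=O(u^p)$. ∎

By the scaling in (L1), a.s. every point of $\mathbb C$ lies in arbitrarily small discs with $\lambda>0$.

Let $\rho_i$ be the largest distance from $\eta(\varepsilon i)$ to a point of the *cell* $\eta([\varepsilon i,\varepsilon(i+1)])$ or to the position of an endpoint of $e_i$. Put $d_v=\max\{\rho_i:v\in e_i\}$. Then

$$|x_u-x_v|\le2\min(d_u,d_v)\quad\text{for adjacent }u,v.\tag{4.1}$$

**Lemma 5.** Suppose that the interval $J$ contains $\eta^{-1}(3B)$ and that $\sqrt\varepsilon+2\operatorname{err}(J)<\lambda(B)/2$. If $\eta(\varepsilon i)\in B$, then all the points defining $\rho_i$ lie in $2B$.

*Proof.* Write $\lambda=\lambda(B)$ and $s_j=\varepsilon i_j$, with $i_j$ as in (2.1). Suppose that $\eta(s_0),\dots,\eta(s_j)\in2B$ and that the next step uses the first coordinate, say.

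Let $t'$ be the first time after $s_j$ that $L$ has fallen by $\lambda/2$. Then $d_L(s_j,t')=\lambda/2$, so $\eta(t')\in3B$ and $t'\in J$. By time $t'$ the rescaled walk has fallen by more than $\sqrt\varepsilon$. Hence $s_{j+1}<t'$, and $s_{j+1}\in J$.

By (2.1), $s_0,\dots,s_{j+1}$ is now a $\lambda/2$-chain, so $\eta(s_{j+1})\in2B$. Induction handles both endpoints of $e_i$. Finally, $(s_0,t)$ is a $\lambda/2$-chain for $s_0<t\le s_0+\varepsilon\le s_1$, which handles the cell. ∎

Let $V(A)$ be the subgraph of $\mathbb T$ induced by the vertices with position in $A$.

**Lemma 6.** In any coupling, suppose that along a sequence $\varepsilon\to0$ we have $Z^\varepsilon\to Z$ locally uniformly and the times $\varepsilon t_v$, $v\in\mathbb T$, become dense. Then a.s.:

(a) $d_v\to0$ uniformly for $x_v$ in compact sets.

(b) If $x_u,x_v\to z$, then $u,v$ are joined by paths in $\mathbb M$ whose positions tend uniformly to $z$. If $u,v\in\mathbb T$, the paths can be taken in $\mathbb T$.

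(c) For concentric discs $B'\Subset B''$ and small $\varepsilon$, $V(B')$ lies in one component of $V(B'')$, and $V(\mathbb C\setminus B'')$ lies in one infinite component of $V(\mathbb C\setminus B')$.

*Proof.* Lemma 5 gives $\rho_i\to0$ uniformly for bounded $\varepsilon i$. If $v\in e_i$, one coordinate of $S$ stays above its final value on $[i,t_v)$. Both coordinates of $Z$ are unbounded below in the past, so boundedness of $\varepsilon t_v$ forces boundedness of $\varepsilon i$. This proves (a), without using density.

For (b), pass to a subsequence on which $\varepsilon t_u\to s$ and $\varepsilon t_v\to t$. Consecutive top edges share a vertex, which handles $s=t$. By (L2) it remains to treat, say, $d_L(s,t)=0$. Use the path of left stack edges between the left top nodes at the two times. Each node on it is on top at an intermediate time whose $d_L$-distance from $s$ is $o(1)$. Its position therefore tends to $z$. Erasing excursions into 2-cycles gives the statement for $\mathbb T$.

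By (b) and density, any curve can be followed closely by a path in $\mathbb T$. A vertex positioned outside $B''$ can be joined to one near $\partial B''$ by following any path to $V(B'')$ until just before it enters. Finally, $V(B'')$ is finite. These facts give (c). ∎

## 5. The energy bound

We first work with $h^0$, for which $\eta$, $Z$ and $\lambda$ are defined by the same local rules. Put
$$m(z,r)=r^{\gamma Q}e^{\gamma h^0_r(z)}.$$
The configuration $(h^0(z+r\cdot)-h^0_r(z),\ \hat h(z+r\cdot))$ has the law of $(h^0,\hat h)$. Its masses are the original ones divided by $m(z,r)$, and its lengths are divided by $\sqrt{m(z,r)}$. For a function $W$ of $(h^0,\hat h)$, let $W(z,r)$ be its value on this rescaled configuration.

Let $J_0$ be the smallest interval containing $\eta^{-1}(\overline B(0,3))$. Define
$$Y=\mu_{h^0}(B(0,7)),\qquad K=\max_{J_0}|\eta|,\qquad T=1+\max_{t\in J_0}|t|,\qquad G=\sup_{s<t}\frac{|Z_t-Z_s|}{\sqrt{t-s}\,\Lambda(s,t)^2}.$$
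For a large constant $C_1$, put
$$X=C_1\Big[1+\lambda(\mathbb D)^{-1}(1+G^2)\log^5(e+K+T)\Big]^4.$$

**Lemma 7.** $X$ has all moments.

*Proof.* The logarithm has all moments by (L4) and (2.3). For $B=B(z,r)$, put
$$H(B)=\sup_{\eta([s,t])\subset B}\frac{|Z_t-Z_s|}{\sqrt{t-s}\,\log(e+m(z,r)/(t-s))}.$$

Take $B=B(\frac12,\frac1{10})$. For the cone, the corresponding $m$ is lognormal. So $\sqrt m/\lambda(B)$ and $H(B)$ have all moments, by Lemma 4, (2.3) and (3.3). Both depend only on the unparametrized curve and the field in $4B$. There, by Cameron–Martin, the law of $h^0$ has a density with all moments with respect to that of $h$. By Cauchy–Schwarz both variables have all moments for $h^0$. For $h^0$, their laws do not depend on $B$.

It remains to bound $G$. For integers $l\geq0$, let $m_l=m(0,e^l)$ and $\theta_l=\inf\{|t|:|\eta(t)|=e^l\}$. The process $\log m_l$ is a Gaussian random walk with drift $\gamma Q>2$. The variables $\theta_l/m_l$ are identically distributed, with all negative moments by (2.2). Union bounds give a variable $V\ge1$ with all moments such that, for every $l$,
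$$H(B(0,e^l))\le V(1+l),\qquad|\log m_l|\le V(1+l),\qquad\log\theta_l\ge l-V.$$
Given $s<t$, take $l=\lceil V+\Lambda(s,t)\rceil$. Then $\eta([s,t])\subset B(0,e^l)$, and these bounds give $G\le CV^4$. ∎

Below, sums over $r$ run over $r=2^{-k}$, $k\ge0$. Set
$$D_\varepsilon(z)=\sum_r\frac{m(z,r)}\varepsilon\,Y(z,r)\,\mathbf 1\Big\{\frac{m(z,r)}\varepsilon\le X(z,r)\Big\}.$$

**Lemma 8.** There is a constant $C$ such that $\big(\int_AD_\varepsilon-C|A|\big)_+\to0$ in probability for every closed square $A\subset\mathbb D$.

*Proof.* Fix $q=5/4$ and write $a_k(z)=\log m(z,2^{-k})$. For $0\le W\in L^q$, put
$$F^W_x(z)=\sum_{k\ge0}W(z,2^{-k})\,\mathbf 1\{a_k(z)\in[x,x+1)\}.$$
Let $E_M=\{\sup_{\mathbb D}|a_0|\le M\}$ and $I=[x-M,x+M+1]$. Stationarity in $k$ gives, for $z\in\mathbb D$,

$$\begin{aligned}\mathbb E[F_x^W(z);E_M]&\le\sum_{k\ge0}\mathbb E\big[W(z,2^{-k});\,a_k-a_0\in I\big]\\&=\mathbb E\big[W(z,1)\,\#\{k\ge0:a_0-a_{-k}\in I\}\big]\le C_M\|W\|_q.\end{aligned}\tag{5.1}$$

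The last step is Hölder's inequality. The number of visits of a Gaussian walk with nonzero drift to an interval of given length has all moments, uniformly in the interval. Thus the sum over scales costs only a constant.

We claim that

$$\Big(\int_AF^W_x-C\|W\|_q|A|\Big)_+\to0\quad\text{in probability as }x\to-\infty.\tag{5.2}$$

First let $W$ be bounded and depend on the fields in a bounded disc. The same visit bound shows that $F_x^W(z)$ is bounded in every $L^p$, uniformly in $x$ and $z\in A$. For each $\delta>0$, with probability tending to one, only terms determined by the fields in $B(z,\delta)$ contribute. By (L3), covariances at distinct points tend to $0$. Hence $\operatorname{Var}\int_AF^W_x\to0$. Now (5.1), with $M$ fixed so that $\mathbb P(E_M)\ge\frac12$, gives (5.2).

A general $W$ is an $L^q$-limit of such functions, by martingale convergence. The error is controlled by (5.1) on each $E_M$, and $\mathbb P(E_M)\to1$. This proves (5.2).

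Finally,
$$D_\varepsilon\le\sum_{j\in\mathbb Z}F^{W_j}_{j+\log\varepsilon},\qquad W_j=e^{j+1}Y\mathbf 1\{X\ge e^j\}.$$
Since $Y\in L^{7/5}$ and $X$ has all moments, $\sum_j\|W_j\|_q<\infty$. Apply (5.2) to finitely many terms and (5.1) to the rest. ∎

We return to the cone and the coupling of §3.

**Proposition 9.** There is a constant $C$ such that every sequence $\varepsilon\to0$ has a subsequence along which, a.s.,
$$\limsup\sum_{v:\,x_v\in A}d_v^2\le C|A|\quad\text{for all compact }A\subset\mathbb C\setminus\{0\}.\tag{5.3}$$

*Proof.* Take a closed square $A$, a slightly larger one $A'$, and an open set $U\supset A'$ with $\overline U\subset\mathbb D\setminus\{0\}$. Choose $f\in C_c^\infty(\mathbb D)$ such that $\tilde h=h^0+f$ equals $h$ on $U$. Compute $m,X,Y,G,K,T,D_\varepsilon$ from $\tilde h$. Lemma 8 still holds, by absolute continuity.

*Claim.* A.s. there is $r_0>0$ such that the following holds for all $z\in A'$, $r<r_0$ and $\varepsilon$. If $N:=m(z,r)/\varepsilon>X(z,r)$, then $B(z,r)$ satisfies the hypothesis of Lemma 5.

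We suppress the arguments $(z,r)$. By (L4) and $Q>2$, we have $r^C\le m\le r^c$ uniformly for small $r$. It suffices to find an interval $J\supset\eta^{-1}(B(z,3r))$ with

$$\operatorname{err}(J)\le C\sqrt\varepsilon\,(1+G^2)\log^5(e+K+T+N),\tag{5.4}$$

where $C$ is deterministic. Indeed, the logarithmic factor is at most $CN^{1/4}\log^5(e+K+T)$, while $\lambda(B(z,r))$ is $\sqrt{\varepsilon N}$ times its rescaled value. The definition of $X$ then gives the claim.

Suppose first that $K\ge r^{-1/2}$. Take a fixed interval $J\supset\eta^{-1}(\mathbb D)$. We have $1/\varepsilon=N/m\le NK^{2C}$, so (3.4) gives (5.4). For small $r$, the two spare logarithms absorb the random constant in (3.4).

Suppose next that $K<r^{-1/2}$. Take $J=\tau_z+[-mT,mT]$, where $\tau_z$ is the hitting time of $z$. The segment covering $B(z,3r)$ lies in $B(z,\sqrt r)\subset U$. So $J$ contains the required times, and $|J|\le2m+2\mu(B(z,\sqrt r))\to0$ uniformly.

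The boundary length processes of $h$ and $\tilde h$ have the same increments in a window around $\tau_z$, whose size is bounded below uniformly on $A'$. Apply the rescaled form of (3.1). Intervals inside this window contribute at most $C(1+G^2)\log^4(e+T+N)$ to the supremum, by the definition of $G$. The other intervals have length bounded below, so by (3.3) they contribute $O(|J|^{1/4})$, which is at most $1$ for small $r$. This proves (5.4) and the claim.

Now suppose that $\eta(\varepsilon i)\in A$, and choose a dyadic $r$ with $3r<\rho_i\le6r$. These radii tend to $0$ uniformly. For every $z\in B(\eta(\varepsilon i),r)$, the conclusion of Lemma 5 fails for $B(z,r)$. Hence $m(z,r)/\varepsilon\le X(z,r)$.

Moreover, cell $i$ has mass $\varepsilon$ and lies in $B(z,7r)$. So a given pair $(z,r)$ arises from at most $m(z,r)Y(z,r)/\varepsilon$ indices $i$. Integrating over $z$ gives, for small $\varepsilon$,
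$$\sum_{i:\,\eta(\varepsilon i)\in A}\rho_i^2\le\frac{36}\pi\int_{A'}D_\varepsilon(z)\,dz.$$

Each edge has two endpoints, and $d_v\to0$ locally uniformly. Lemma 8 therefore gives the required bound in probability for squares in $\mathbb D\setminus\{0\}$. The scaling in (L1), with integer $b$, extends it to arbitrarily large punctured discs with the same constant. Take a diagonal subsequence over $b$ and rational squares, and cover compact sets by squares. ∎

## 6. Subsequential limits are quasiconformal

Let $\zeta^\varepsilon(\varepsilon i)$ be the centre of the circle of the first vertex of $\mathbb T$ closed at or after time $i$, and interpolate linearly. Normalize the oriented packing by $\zeta^\varepsilon(1)=0$ and $\zeta^\varepsilon(2)=1$, which is possible with probability tending to one. Note that $\zeta^\varepsilon$ is a function of the word alone.

**Proposition 10.** Fix a realization and a sequence for which Lemma 6 and (5.3) hold. Along a subsequence, there is a quasiconformal embedding $\varphi:\mathbb C\setminus\{0\}\to\mathbb C$ such that $|c_v-\varphi(x_v)|+r_v\to0$, uniformly for $x_v$ in compact subsets of $\mathbb C\setminus\{0\}$.

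*Proof.* We use the fact that the discs meeting a compact path form a connected subgraph of $\mathbb T$, since every interstice is triangular.

*An annulus estimate.* Fix $z\ne0$ and $0<s\ll t<|z|$. By Lemma 6(c), there are connected sets
$$V(B(z,s))\subset A_0\subset V(B(z,2s)),\qquad V(B(z,t)^c)\subset A_1\subset V(B(z,t/2)^c),$$
with $A_1$ infinite. Let $E_0,E_1$ be the unions of their discs, and put $a=\operatorname{diam}E_0$ and $b=\operatorname{dist}(E_0,E_1)$. Define
$$\omega(v)=\frac{Cd_v}{|x_v-z|\log(t/s)}\,\mathbf 1\{s\le|x_v-z|\le t\}.$$
By (4.1), every path from $A_0$ to $A_1$ has $\omega$-weight at least $1$ for small $\varepsilon$. By (5.3), $\limsup\sum\omega^2\le C/\log(t/s)$.

Both $E_0$ and $E_1$ contain continua of diameter at least $a$ in a disc of radius $R=3(a+b)$. Choose two directions, making an angle of at least $\pi/6$, along which the respective continua have projections of length at least $a/2$. For each continuum choose a uniform point of its projection and take the perpendicular line. The two lines meet within distance $CR$, and so give a random path from $E_0$ to $E_1$.

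This path meets $P_v$ with probability at most $C\min(r_v,R)/a$. By disjointness, $\sum\min(r_v,R)^2\le CR^2$ over the discs it can meet. Cauchy–Schwarz gives $1\le C\|\omega\|_2R/a$. Thus, for large $t/s$ and small $\varepsilon$,

$$a\le Cb/\sqrt{\log(t/s)}.\tag{6.1}$$

*Compactness.* For small $t$, the set $E_1$ contains $0$ or $1$, so $b\le1+\operatorname{dist}(0,E_0)$. By (6.1) and connectedness of $\mathbb C\setminus\{0\}$, local boundedness propagates from the point $\eta(1)$. Then (6.1) gives asymptotic equicontinuity and vanishing radii. Arzelà–Ascoli gives a continuous limit $\varphi$, with $\varphi(\eta(1))=0$ and $\varphi(\eta(2))=1$.

*Injectivity.* Suppose that $\varphi(z)=\varphi(z')$ with $z'\ne z$, and take $t<|z-z'|$. Then $b\to0$, so (6.1) makes $\varphi$ constant near $z$. A fibre with two points is therefore open and closed, which is impossible.

It follows that $a$, and hence $b$, stays bounded below for fixed $z,s,t$. So any discs approaching $\varphi(z)$ have positions tending to $z$.

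*Distortion.* Let $\psi=\varphi^{-1}$. For a segment $[y,y+\ell e]$ in its domain, with $|e|=1$, the last observation and (4.1) give
$$|\psi(y+\ell e)-\psi(y)|\le\liminf\ 2\sum_{P_v\cap[y,y+\ell e]\neq\emptyset}d_v.$$
The set of $y$ for which $P_v$ appears has area $2\ell r_v+\pi r_v^2$. Integrate in $y$, apply Fatou's lemma, Cauchy–Schwarz and (5.3), divide by $\ell$, and let $\ell\to0$. This shows that the distributional derivative of $\psi$ is a measure satisfying
$$|D\psi|(E)\le C|E|^{1/2}|\psi(E)|^{1/2}$$
for relatively compact open $E$.

Thus $\psi\in W^{1,1}_{\rm loc}$, and it is differentiable a.e. by the Gehring–Lehto theorem. Lebesgue differentiation gives $|D\psi|^2\le C|\det D\psi|$ a.e. The right side is locally integrable, so $\psi$ and $\varphi$ are quasiconformal. ∎

Proposition 10 shows that $\zeta^\varepsilon$ is tight in $C(\mathbb R\setminus\{0\})$. Applying this also to the word shifted by $3/\varepsilon$ gives tightness in $C(\mathbb R)$.

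Let $\Pi$ be any subsequential limit law of $(Z^\varepsilon,\zeta^\varepsilon)$, and let $(Z,\zeta)\sim\Pi$. Sample $(h,\eta)$ from its conditional law given $Z$, independently of everything else. Then:

- $\zeta=\varphi\circ\eta$ away from time $0$, for a quasiconformal embedding $\varphi$ of $\mathbb C\setminus\{0\}$. Indeed, along a further subsequence, $\zeta^\varepsilon$ a.s. approaches a $Z$-measurable compact set of such curves.
- $\Pi$ is stationary under time shifts, when $Z$ is taken modulo constants and $\zeta$ modulo similarities.

**Surrounding cycles.** Suppose that Lemma 6 holds, and that $c_v-\varphi(x_v)\to0$ for positions near a closed disc $\overline U$, with $\varphi$ a homeomorphism. The radii there tend to $0$, because neighbouring centres become close. Follow $\partial U$ by a closed walk in $\mathbb T$. The polygon through its centres winds around the image of the centre of $U$, and so does one of its simple cycles. This cycle eventually surrounds any given compact subset of $\varphi(U)$. By Lemma 6(c), every vertex it encloses has position within $o(1)$ of $\overline U$.

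## 7. The limit is conformal

Let $\beta$ be the Beltrami coefficient of $\varphi$ or of $\bar\varphi$, whichever preserves orientation.

**Lemma 11.** Let $I$ be a compact interval. Suppose that two sequences of i.i.d. words agree on the steps in $I/\varepsilon$. Suppose that their pairs $(Z^\varepsilon,\zeta^\varepsilon)$ converge jointly in law to $(Z,\zeta)$ and $(Z',\zeta')$, both of law $\Pi$. Then $\beta|_{O_I}$ is a.s. the Beltrami coefficient of the map $\eta(t)\mapsto\zeta'(t)$.

*Proof.* By Skorokhod representation and passing to a subsequence, assume that the convergence is almost sure and that Lemma 6 applies to both sequences. By (L2), there is a conformal map $g:O_I\to O'_I$ with $g\circ\eta=\eta'$. Fix a disc $U\Subset O_I\setminus\{0\}$.

By Lemma 6(a), for a vertex positioned near $\overline U$, the whole lifetime of its closed node lies inside $I/\varepsilon$. The construction in §2.1 then shows that these vertices, with their incident edges and triangles, are the same in $\mathbb M$ and $\mathbb M'$.

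The cores also agree there. Suppose that such a vertex $v$ is not in $\mathbb T$. It lies in a finite component $F$ of $\mathbb M\setminus\{p,q\}$, where $p,q$ are the vertices of a 2-cycle. By Lemma 6(b), every vertex of $F$ positioned within distance $1$ of $x_v$ is joined to $\mathbb T$ by a path of diameter $o(1)$. That path must visit $p$ or $q$. By (4.1) and connectedness, all of $F\cup\{p,q\}$ is positioned within $o(1)$ of $x_v$. So $F$ is also a finite component of $\mathbb M'\setminus\{p,q\}$. Since $\mathbb T'$ is 3-connected, $v\notin\mathbb T'$. The argument is symmetric.

Take surrounding cycles for discs increasing slowly to $U$. They bound triangulated discs common to $\mathbb T$ and $\mathbb T'$, packed in $\varphi(U)$ and in $\varphi'(g(U))$. By (HS), $\varphi'\circ g\circ\varphi^{-1}$ is conformal or anticonformal on $\varphi(U)$. This is the assertion. ∎

**Proposition 12.** A.s., $\beta=0$ almost everywhere.

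*Proof.* *Step 1: $\beta$ is a function of $(h,\eta)$.* Let $I_1,I_2$ be compact intervals with disjoint interiors. Form $w^j$ by keeping $w$ on $I_j/\varepsilon$ and resampling it independently elsewhere. Then $w^1$, $w^2$ and the remaining letters of $w$ are independent.

Pass to a joint subsequential limit. The pairs $(Z^1,\zeta^1)$ and $(Z^2,\zeta^2)$ and the increments of $Z$ outside $I_1\cup I_2$ are independent. Given $(h,\eta)$, the curves $\zeta^1,\zeta^2$ are therefore independent. The conditional law of $\zeta^j$ depends only on the increments of $Z$ on $I_j$. By Lemma 11, $\beta|_{O_{I_1}}$ and $\beta|_{O_{I_2}}$ are conditionally independent.

Partition $\mathbb R$ into intervals $I_j$ of length $\ell$. The sets $O_{I_j}$ are disjoint and cover almost every point. Since $|\beta|\le1$, for $f\in C_c(\mathbb C)$ we get
$$\operatorname{Var}\Big(\int f\beta\ \Big|\ h,\eta\Big)\le\|f\|_\infty^2\sum_j|O_{I_j}\cap\operatorname{supp}f|^2.$$
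This tends to $0$ with $\ell$, by continuity and properness of $\eta$.

*Step 2: $\beta$ is deterministic.* By Step 1 and Lemma 11, the conditional law of $\beta|_{O_I}$ is a point mass. It is obtained from $\eta|_I$ and the conditional law of $\zeta|_I$, modulo similarities, given the increments of $Z$ on $I$. By stationarity this rule does not depend on the location of $I$. So there is a measurable $F_\ell$ such that, for each $s$, a.s.
$$\beta|_{O_{[s,s+\ell]}}=F_\ell\big((\eta(s+t),\,Z_{s+t}-Z_s)_{0\le t\le\ell}\big).$$
By Fubini this holds a.s. for almost every $s$.

Fix $z$ with $|z|\ne0,1$. Define $\beta(z)$ as the limit of averages over small discs, or as $0$ if there is no limit. Using almost every $s\in(\tau_z-\ell,\tau_z)$, we see that $\beta(z)$ is determined by
$$(\eta(\tau_z+t),\,Z_{\tau_z+t}-Z_{\tau_z})_{|t|\le\ell}.$$
For any $\delta>0$, this piece is determined by the fields in $B(z,\delta)$ with probability tending to one as $\ell\to0$. So $\beta(z)$ is measurable with respect to the germ σ-field at $z$. By (L1) and (L3) it is a.s. constant. By Fubini, $\beta$ is deterministic.

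*Step 3: symmetry.* Rotating $(h,\eta)$ preserves its law and does not change $Z$. The deterministic conformal structure defined by $\beta$ is therefore invariant under all rotations about $\eta(0)$.

This invariance is a property of $(Z,\zeta)$. By stationarity, the structure is a.s. also invariant under all rotations about $\eta(1)\ne\eta(0)$. These rotations generate all orientation-preserving isometries. Translation invariance makes $\beta$ constant, and rotation invariance makes the constant zero. ∎

## 8. Proofs of the theorems

*Proof of Theorem 3.* By Proposition 12, $\varphi$ is injective and conformal or anticonformal on $\mathbb C\setminus\{0\}$. It is bounded near $0$, because $\zeta$ is continuous. It therefore extends to a similarity.

By the normalization, every subsequential limit $\zeta$ equals $(\eta-\eta(1))/(\eta(2)-\eta(1))$ or its complex conjugate. Both are functions of $Z$, which is fixed in our coupling. So, after applying suitable similarities, $\zeta^\varepsilon\to\eta$ locally uniformly in probability.

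Since $c_v=\zeta^\varepsilon(\varepsilon t_v)$ and $\eta$ is proper, $c_v-x_v\to0$ uniformly for $x_v$ in compact sets. The corresponding radii tend to $0$ by (4.1) and Lemma 6(a). Finally, a surrounding cycle for a large disc shows that all circles meeting a given compact set have bounded positions. ∎

*Proof of Theorem 1.* By the ergodic theorem, $(\varepsilon/\theta)\sum_{v\in\mathbb T}\delta_{\varepsilon t_v}$ converges vaguely in probability to Lebesgue measure on $\mathbb R$. The image of Lebesgue measure under $\eta$ is $\mu$. In the normalization of Theorem 3, therefore,
$$\frac\varepsilon\theta\sum_{v\in\mathbb T}\delta_{c_v}\to\mu\quad\text{vaguely in probability.}$$

Now condition on the event that the root face is in the core, so that $\mathbb T$ is the simple UIPT. This event has a fixed positive probability, so convergence in probability is preserved. It can be approximated by events depending on finitely many letters. It is therefore asymptotically independent of $Z^\varepsilon$, hence of $(h,\eta)$, and the limiting law is unchanged.

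Take $1/\varepsilon=\lfloor n/\theta\rfloor$. The centre of the root circle tends to $\eta(0)=0$. Since $\mu$ has full support, $R\mapsto\mu(B(0,R))$ is strictly increasing, so $R_n\to R_*$ in these coordinates. Rescaling and using the $O(2)$-invariance of the law of $\mu$ gives part 1. Part 2 is the bound on radii in Theorem 3. ∎
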